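\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\paragraph#1{\medskip\noindent\textbf{#1}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bJ}{\mathbf J}
\newcommand{\NN}{\mathcal N}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}
\renewcommand{\Re}{\operatorname{Re}}
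\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[The phase diagram of the complex spherical $p$-spin model]
{The phase diagram of the spherical $p$-spin model at complex temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the limiting log-partition function of the spherical pure $p$-spin glass in the whole complex temperature plane, for every $p\ge3$, together with the limiting distribution of the zeros of its partition function. There are three phases, as predicted by Obuchi and Takahashi with the replica method. They are analogous to those of the random energy model, but their boundaries are different. Compact subsets of the high temperature phase and of the glassy phase contain only $O(\log N)$ zeros. In the third phase, the zeros have an explicit positive density in the plane.
\end{abstract}
\maketitle

\section{Introduction}

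\subsection{The spherical $p$-spin model}
Fix an integer $p\ge3$. Let $S_N=\{x\in\R^N:|x|^2=N\}$, let $\dd x$ be the uniform probability measure on $S_N$, and write $\hat x=x/\sqrt N$. Let $J\in(\R^N)^{\otimes p}$ have independent standard Gaussian entries. The \emph{spherical pure $p$-spin model} \cite{CS} is the Gaussian field
\begin{equation}
H_N(x)=\sqrt N\,J\cdot\hat x^{\otimes p},\qquad \E H_N(x)H_N(y)=NR^p,\qquad R=\hat x\cdot\hat y .
\end{equation}
The dot always denotes the bilinear product, also for complex tensors, and $|\cdot|$ is the Euclidean norm. We write w.h.p.\ for ``with probability tending to one as $N\to\infty$''.

\subsection{A spin glass with complex weights}
The \emph{partition function} at inverse temperature $\beta=\sigma+i\tau\in\C$ is the random entire function
\begin{equation}
Z_N(\beta)=\int_{S_N}e^{\beta H_N(x)}\,\dd x .
\end{equation}
For real $\beta$, the limit of $\frac1N\log Z_N(\beta)$ is known \cite{CS,T06,S23}, and the model has a transition to a phase with broken replica symmetry. For non-real $\beta$, the size of $Z_N(\beta)$ is decided by exponentially large cancellations.

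\paragraph{Motivation and related literature.}
In the approach of Lee and Yang \cite{LY}, phase transitions are read off from the complex zeros of the partition function. Derrida \cite{D} carried out this program for the random energy model (REM) and found three phases. In one of them the zeros fill a two-dimensional region. Rigorous phase diagrams are available for polymers on trees \cite{DES}, the REM and its generalization \cite{KK1,KK2}, Gaussian multiplicative chaos \cite{LRV} and branching Brownian motion \cite{HK}. Our starting point is the work of Fels, Hartung and Klimovsky \cite{FHK}, who found the same three phases in the weakly correlated continuous REM.

All of these models are built from independent increments, and the proofs rely on this to truncate the partition function. Random energy models were introduced as simplifications of mean-field spin glasses, which have no such structure. It is therefore natural to ask whether the three-phase picture holds for an actual spin glass. For the spherical $p$-spin model, Obuchi and Takahashi \cite{OT} predicted by a complex replica method that it does. See also \cite{KDK} for a heuristic approach through complex saddle points. The rigorous results we know of concern high temperatures. Bencs, Huang, Lee, Liu and Regts \cite{BHLLR} proved that Ising and spherical mixed $p$-spin models have no zeros inside the disc where the second moment method applies. See \cite{BHLLR2} for further work on zero-freeness. To our knowledge, the phase diagram in the whole plane has not been established before for any $p$-spin model with $p\geq3$.

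\subsection{Main results}
The function
\begin{equation}\label{eq:G}
G(s)=\frac{(s-1)(s+p-1)}{ps}-\log s\quad\text{satisfies}\quad G'(s)=\frac{(s-1)(s-p+1)}{ps^2}.
\end{equation}
Hence it has a unique zero $\mu>p-1$, and $G\le0$ on $(0,\mu]$. Put $\omega=(p\mu)^{-1/2}$, $\zeta_0=(\mu-1)/2$ and $\HH=\{\Re\zeta>\zeta_0\}$. For $\Re\zeta>0$, define
\begin{equation}
\gamma(\zeta)=\omega\zeta\Bigl(1+\frac1\zeta\Bigr)^{p/2},\qquad
g(\zeta)=\omega^2\Bigl(\bigl(\mu+\tfrac p2-1\bigr)\zeta-\tfrac12\zeta^2\Bigr)-\tfrac12\log(1+\zeta).
\end{equation}
By Lemma~\ref{lem:geom} below, $\gamma$ maps $\HH$ conformally onto a domain $\Omega$ in the right half-plane. For $\beta\in\pm\Omega:=\Omega\cup(-\Omega)$, define $\zeta(\beta)\in\HH$ by $\gamma(\zeta(\beta))=\pm\beta$. The critical inverse temperature and the ground state energy of the real model are \cite[Theorem~1]{S23}
\begin{equation}
\beta_c=\gamma(\mu-1),\qquad E_0=\omega(\mu+p-1).
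\end{equation}
Finally, let
\begin{equation}\label{eq:psi}
\psi(\rho)=\tfrac12\max_{0\le r<1}\bigl\{\rho^2r^p+\tfrac12\log(1-r^2)\bigr\},\qquad \beta_*=\max\{\rho\geq0:\psi(\rho)=0\}.
\end{equation}
For $\rho\ge\beta_*$, the positive maximizer $r(\rho)$ is the larger root of $p\rho^2r^{p-2}(1-r^2)=1$ in $(0,1)$. The three phases are
\begin{equation}
\begin{gathered}
B_1=\{|\beta|<\beta_*\}\cup\{\beta\in\pm\Omega:\ |\beta|<\beta_c,\ \Re g(\zeta(\beta))<0\},\\
B_2=(\pm\Omega)\setminus\overline{B_1},\qquad B_3=\C\setminus\overline{B_1\cup B_2}.
\end{gathered}
\end{equation}
Thus $B_1$ is a disc with two tips that reach $\pm\beta_c$, the set $B_2$ contains the rest of the real axis beyond the tips, and $B_3$ contains the imaginary axis outside the closed disc.

\begin{theorem}[Phase diagram]\label{thm:main}
Let $p\ge3$. Then
\begin{equation}\label{eq:f}
\lim_{N\to\infty}\frac1N\log|Z_N(\beta)|=f(\beta):=\frac{\sigma^2-\tau^2}2+
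\begin{cases}
0,&\beta\in\overline{B_1},\\
\Re g(\zeta(\beta)),&\beta\in\overline{B_2},\\
\psi(|\beta|),&\beta\in\overline{B_3},
\end{cases}
\end{equation}
in probability, both in $L^1_{\rm loc}(\C)$ and at every fixed $\beta\notin\partial B_1$.
\end{theorem}

\begin{theorem}[Zeros]\label{thm:zeros}
The counting measure of the zeros of $Z_N$, divided by $N$, converges vaguely in probability to $\frac1{2\pi}\Delta f$. With $r=r(|\beta|)$ and $\zeta=\zeta(\beta)$, this measure is the sum of
\begin{itemize}
\item[(i)] the area density $\dfrac{2r^p}{\pi(pr^2-p+2)}$ on $B_3$,
\item[(ii)] the length density $\beta_*r^p/(2\pi)$ on $\partial B_1\cap\partial B_3$,
\item[(iii)] the length density $\omega^2|\zeta(\mu-1-\zeta)|/(2\pi|\beta|)$ on $\partial B_1\cap\partial B_2$.
\end{itemize}
\end{theorem}

\begin{remark}
(1) The sets $B_1,B_2,B_3$ are the phases P1, SG and P2 of \cite{OT}. For $p=3$, we get $\sqrt2\beta_*\approx1.3988$ and $\sqrt2\beta_c\approx1.7063$. These are the values found there, in a normalization with half our variance.
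(2) The boundary between $B_2$ and $B_3$ is curved and asymptotic to the lines $|\sigma|=E_0/2$. Unlike in the REM, the density of zeros in $B_3$ is not constant.
(3) We do not prove convergence at individual points of $\partial B_1$, nor limit laws for the fluctuations.
\end{remark}

\paragraph{Phases $\boldsymbol{B_1}$ and $\boldsymbol{B_2}$.}
Here $f$ is harmonic, and the error terms are logarithmic.

\begin{theorem}\label{thm:B12}
For every compact $\mathcal K\subset B_1\cup B_2$ there is a constant $C$ such that w.h.p.\ $Z_N$ has at most $C\log N$ zeros in $\mathcal K$. For each fixed $\beta\in\mathcal K$, w.h.p.\ $\bigl|\log|Z_N(\beta)|-Nf(\beta)\bigr|\le C\log^2N$.
\end{theorem}

The proof replaces truncation by complex analysis. The second moment of $Z_N$ is sharp on the boundary between $B_2$ and $B_3$, and the ground state energy controls $Z_N$ at infinity. A Phragm\'en--Lindel\"of argument, applied after suitable Taylor terms have been removed, carries this information into $\Omega$.

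\paragraph{Phase $\boldsymbol{B_3}$.}
Here $|Z_N|^2$ is typically as large as its mean.

\begin{theorem}\label{thm:B3}
Let $|\beta|>\beta_*$ and $\beta\notin\pm\Omega$. There is $c>0$ such that w.h.p.\ $\bigl|\log|Z_N(\beta)|-Nf(\beta)\bigr|\le N^{1-c}$.
\end{theorem}

To prove this, we show that weighting the disorder by a smoothed version of $|Z_N|^2$ costs little entropy. Conditional second moments of complex partition functions go back to \cite{DES}. The entropy bound is modelled on the treatment of planted models in \cite{CKPZ,LM}, which combines a pinning perturbation with the cavity scheme of Aizenman, Sims and Starr \cite{ASS}. In our setting the posterior weights are complex. A Hilbert space representation takes the place of positivity.

\paragraph{Outline of the article.}
Section~\ref{sec:upper} describes the phases and proves that $f$ is an upper envelope for $\frac1N\log|Z_N|$. Section~\ref{sec:B12} treats $B_1$ and $B_2$, and Section~\ref{sec:B3} treats $B_3$. Theorems~\ref{thm:main} and~\ref{thm:zeros} are deduced in Section~\ref{sec:end}.

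\section{Upper envelope}\label{sec:upper}

The aim of this section is the following bound.

\begin{proposition}\label{prop:upper}
For every compact $\mathcal K\subset\C$ there is $C$ such that w.h.p.\ $|Z_N(\beta)|\le N^Ce^{Nf(\beta)}$ for all $\beta\in\mathcal K$.
\end{proposition}

We use two known facts about the real model. By \cite[Corollary~2]{SZ}, the sequence $\max H_N-NE_0+c\log N$ is tight for some $c>0$. In particular,
\begin{equation}\label{eq:GS}
\max_{S_N}|H_N|\le NE_0\quad\text{w.h.p.}
\end{equation}
By \cite[Theorem~2]{S17}, for each sufficiently large real $\beta$ there is $C$ such that
\begin{equation}\label{eq:real}
|\log Z_N(\beta)-Nf(\beta)|\le C\log N\quad\text{w.h.p.}
\end{equation}
In \cite{S17} and \cite[Theorem~2]{S23}, the limit is written as
\[
\beta E_0q^{p/2}+\tfrac12\log(1-q)+\tfrac12\beta^2\bigl(1-q^p-pq^{p-1}(1-q)\bigr),
\]
where $q$ is the larger root of $\beta q^{p/2-1}(1-q)=\omega$ in $(0,1)$; the overlap of \cite{S17} is $\sqrt q$. The substitution $q=\zeta/(1+\zeta)$ turns this expression into $f(\beta)$.

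\subsection{The geometry of the phases}
Put $\zeta_1=p/2-1<\zeta_0$ and $k(\zeta)=\omega^2\zeta(\mu-1-\zeta)$. Direct computation gives
\begin{equation}\label{eq:dg}
(\log\gamma)'(\zeta)=\frac{\zeta-\zeta_1}{\zeta(1+\zeta)},\qquad g'=k\,(\log\gamma)',\qquad g(\mu-1)=\tfrac12G(\mu)=0 .
\end{equation}
So $g\le0$ on $[\zeta_1,\infty)$, with equality only at $\mu-1$. For $\kappa>0$, let
\begin{equation}
a(\kappa)=\kappa-\kappa\log\kappa+\frac{p\kappa}2\log(p\kappa)-\frac{1+p\kappa}2\log(1+p\kappa),\qquad
\rho_*(\kappa)=e^{-a'(\kappa)/2}=\sqrt\kappa\Bigl(1+\frac1{p\kappa}\Bigr)^{p/4},
\end{equation}
and $a(0)=0$. The function $\rho_*$ decreases up to $\kappa_1=(p-2)/(2p)$ and increases afterwards. We have $a(\kappa)=\max_r\{\kappa\log(er^p/\kappa)+\frac12\log(1-r^2)\}$, with maximum at $p\kappa=r^2/(1-r^2)$. Therefore
\begin{equation}\label{eq:psi2}
\psi(\rho)=\max_{\kappa\ge0}\{\tfrac12a(\kappa)+\kappa\log\rho\}.
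\end{equation}
The central object is the family of harmonic functions
\begin{equation}
D_\kappa(\zeta)=\tfrac12a(\kappa)+\kappa\log|\gamma(\zeta)|-\Re g(\zeta),\qquad \Re\zeta>0,\ \kappa\geq0 .
\end{equation}
Suppose that $\zeta,\zeta'$ lie in the right half-plane, $\zeta+\zeta'=\mu-1$, and $\kappa=k(\zeta)=\omega^2\zeta\zeta'$ is positive. Then $(1+\zeta)(1+\zeta')=\mu(1+p\kappa)$. Together with $G(\mu)=0$, this gives
\begin{equation}\label{eq:pair}
\gamma(\zeta)\gamma(\zeta')=\rho_*(\kappa)^2,\qquad g(\zeta)+g(\zeta')=a(\kappa)-\kappa a'(\kappa).
\end{equation}
On the line $\partial\HH$, we may take $\zeta'=\bar\zeta$. There $k=\omega^2|\zeta|^2$ ranges over $[\kappa_0,\infty)$, where $\kappa_0=\omega^2\zeta_0^2$, and
\begin{equation}\label{eq:line}
|\gamma|=\rho_*(k),\qquad D_{k(\zeta)}(\zeta)=0,\qquad \dd D_\kappa=(\kappa-k)\,\dd\log\rho_*(k)\qquad\text{along }\partial\HH .
\end{equation}

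\begin{lemma}\label{lem:geom}
\begin{itemize}
\item[(i)] $\gamma$ maps $\{\Re\zeta>\zeta_1\}$ injectively into the right half-plane. For $\rho>\gamma(\zeta_1)$, the set $\mathcal A_\rho=\{|\gamma|=\rho,\ \Re\zeta>\zeta_1,\ \Im\zeta\ge0\}$ is an arc that starts on the real axis. Along it, $\Im\zeta$ and $\arg\gamma$ increase, while $\Re g$ strictly increases inside $\HH$ and strictly decreases outside $\overline\HH$. The point of $\mathcal A_\rho$ at height $v$ lies in $\HH$ if and only if $\rho>|\gamma(\zeta_0+iv)|$.
\item[(ii)] $\gamma(\zeta_0)\le\beta_*$. If $\kappa_0<\kappa_1$, then $\gamma(\zeta_1)<\rho_*(\kappa_1)$.
\item[(iii)] Let $\rho>\beta_*$ and $r=r(\rho)$. Then $\mathcal A_\rho$ starts in $\HH$ and meets $\partial\HH$ once, at the point $\zeta_\rho$ with $pk(\zeta_\rho)=r^2/(1-r^2)$. Moreover $\Re g(\zeta_\rho)=\psi(\rho)$, and $\rho e^{i\phi}$, $|\phi|\leq\pi$, lies in $\Omega$ if and only if $|\phi|<\arg\gamma(\zeta_\rho)$.
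\end{itemize}
\end{lemma}

\begin{proof}
(i) If $\Re\zeta>\zeta_1$ and $\Im\zeta\ge0$, then $\arg(\zeta-\zeta_1)-\arg\zeta$ and $\arg(1+\zeta)$ both lie in $[0,\pi/2)$. Hence $\Re(\log\gamma)'>0$ on a convex set, and $\log\gamma$ is injective there. Also $0\le\arg\gamma\le\arg\zeta$ when $\Im\zeta\geq0$. The modulus $|\gamma|$ increases to infinity along horizontal rays. On the line $\Re\zeta=\zeta_1$, it first decreases and then increases in $|\Im\zeta|$. So $\mathcal A_\rho$ is a graph over an interval of heights. By the Cauchy--Riemann equations, $\arg\gamma$ increases along it. By \eqref{eq:dg},
\[
\dd\Re g=-\Im k\ \dd\arg\gamma=2\omega^2(\Re\zeta-\zeta_0)\Im\zeta\ \dd\arg\gamma\qquad\text{along }\mathcal A_\rho .
\]

(ii) For $p\ge6$, we have $G(2p-2)=3-\frac9{2p}-\log(2p-2)<0$. So $\mu>2p-2$, which implies $\kappa_0>\kappa_1$. For $\rho=\gamma(\zeta_0)=\rho_*(\kappa_0)$, the local maxima in \eqref{eq:psi2} are then at $0$ and $\kappa_0$. The value at $\kappa_0$ is $g(\zeta_0)<0$, so $\psi(\rho)=0$. The three remaining cases follow from the table, in which $\beta_*^2=\min_r\{-\log(1-r^2)/(2r^p)\}$.
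\[
\begin{array}{c|c|cc|cc}
p&\mu&\gamma(\zeta_1)^2&\rho_*(\kappa_1)^2&\gamma(\zeta_0)^2&\beta_*^2\\\hline
3&2.817&0.799&0.866&0.905&0.978\\
4&5.116&0.782&1.000&1.009&1.228\\
5&7.761&0.746&1.076&1.076&1.406
\end{array}
\]

(iii) By (ii), $\rho>\rho_*(\kappa_0)$. So $\rho_*(\kappa)=\rho$ has exactly one solution $\kappa>\kappa_0$. It exceeds $\kappa_1$, and it is the maximizer in \eqref{eq:psi2}. Now use (i) and \eqref{eq:line}.
\end{proof}

For $\rho>\beta_*$, the function $\Re g$ thus increases along $\mathcal A_\rho\cap\HH$ from a non-positive value to $\psi(\rho)>0$. It follows that $\beta_*<\beta_c$, that $B_1$ and $B_2\cap\Omega$ are connected, and that $f$ is well defined and continuous.

Let $M_\kappa$ be the component of $\{D_\kappa>0\}$ that contains all large real numbers.

\begin{lemma}\label{lem:barrier}
Let $\kappa\ge0$.
\begin{itemize}
\item[(i)] $M_\kappa\subset\{\Re\zeta>\zeta_1\}$.
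\item[(ii)] If $\zeta\in\HH\setminus M_\kappa$ and $D_\kappa(\zeta)>0$, then $|\gamma(\zeta)|<\beta_c$ and $D_\kappa(\zeta)\le-\Re g(\zeta)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By symmetry, it suffices to find a curve in $\{\Re\zeta>\zeta_1\}$ from the real axis to $\zeta_0+i\infty$ on which $D_\kappa\le0$. The curve will follow an arc $\mathcal A_\rho$ up to its last intersection with $\partial\HH$, where $k\ge\kappa_1$, and will then follow $\partial\HH$. On the arc, $D_\kappa+\Re g$ is constant.

\emph{Case $\kappa\le\kappa_0$.} Write $\kappa=k(\zeta_\pm)$ with $\zeta_\pm=\zeta_0\pm s$ and $0\le s\le\zeta_0$. The function $\kappa\mapsto D_\kappa(\zeta_+)$ vanishes at $0$ and at $\kappa_0$. By \eqref{eq:dg} and \eqref{eq:pair}, its derivative is
\[
\frac12\log\frac{\gamma(\zeta_+)}{\gamma(\zeta_-)}=\frac p2\artanh\frac s{1+\zeta_0}-\frac{p-2}2\artanh\frac s{\zeta_0}.
\]
The coefficients of the odd powers of $s$ in this series change sign exactly once, from positive to negative. Hence so does the sum as $s$ increases. The function therefore first decreases and then increases in $\kappa$, and $D_\kappa(\zeta_+)\le0$. Take $\rho=\gamma(\zeta_+)$. Then $D_\kappa$ decreases along the whole curve, by Lemma~\ref{lem:geom}(i) and \eqref{eq:line}.

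\emph{Case $\kappa_0<\kappa\le\kappa_1$.} Take $\rho=\rho_*(\kappa)$, which exceeds $\gamma(\zeta_1)$ by Lemma~\ref{lem:geom}(ii). The arc stays outside $\HH$ up to the point of $\partial\HH$ with $k=\kappa$, where $D_\kappa=0$. It then stays in $\overline\HH$ up to its last intersection with $\partial\HH$. So $D_\kappa$ increases up to that point and decreases along the rest of the curve.

\emph{Case $\kappa>\max(\kappa_0,\kappa_1)$.} By \eqref{eq:line}, $D_\kappa\le0$ on the part of $\partial\HH$ where $k\ge\kappa_1$. If $\kappa_0\geq\kappa_1$, this is the whole line. Otherwise take $\rho=\rho_*(\kappa_1)$. This arc lies outside $\HH$, so $D_\kappa$ increases along it to a non-positive value.

(ii) Let $\zeta\in\HH$, $\rho=|\gamma(\zeta)|$ and $D_\kappa(\zeta)>0$, with $\Im\zeta\geq0$. Suppose that $\rho\ge\beta_c$ or that $\frac12a(\kappa)+\kappa\log\rho>0$. In both cases $\rho>\beta_*$. So we can descend along $\mathcal A_\rho$ to the real axis inside $\HH$, and $D_\kappa$ increases as we do so. Then move to the right along the axis. If $\rho\ge\beta_c$, then $D_\kappa$ keeps increasing, because $k\le0$ there. In the other case, $D_\kappa\ge\frac12a(\kappa)+\kappa\log\rho>0$, because $g\le0$. Hence $\zeta\in M_\kappa$.
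\end{proof}

\subsection{Proof of Proposition~\ref{prop:upper}}
Write
\begin{equation}\label{eq:W}
W(\beta)=e^{-N\beta^2/2}Z_N(\beta)=\sum_{j\ge0}c_j\beta^j .
\end{equation}
Since $\E W(\beta)\overline{W(\beta')}=\iint e^{N\beta\bar\beta'R^p}\dd x\,\dd y$, Stirling's formula gives
\[
\E|c_j|^2=\frac{N^j}{j!}\iint R^{pj}\,\dd x\,\dd y\le C(j+1)e^{Na(j/N)} .
\]
By Markov's inequality, w.h.p.\ $|c_j|\le N(j+1)^2e^{Na(j/N)/2}$ for all $j$. Assume this and \eqref{eq:GS}. The rest of the argument is deterministic. By \eqref{eq:psi2}, $|W(\beta)|\le N^Ce^{N\psi(|\beta|)}$ on $\mathcal K$. This is the claim if $|\beta|\le\beta_*$ or $\beta\notin\pm\Omega$. By symmetry, it remains to treat $\beta=\gamma(\zeta)$ with $\zeta\in\HH$.

For $\Re\zeta\geq\zeta_1$, let $t_j=c_j\gamma^je^{-Ng}$. Then $|t_j|\le N(j+1)^2e^{ND_{j/N}}$. We have $D_\kappa(\zeta)\le-\kappa$ once $\kappa\ge C|\zeta|^2$. So for every $d\ge0$,
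\begin{equation}\label{eq:sum}
\sum_{j:\ D_{j/N}(\zeta)\le d}|t_j(\zeta)|\le CN^4|\zeta|^6e^{Nd}.
\end{equation}
Fix a smooth $\chi\colon\R\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Define
\[
F=\sum_j\chi_jt_j,\qquad\chi_j=\mathbf 1_{M_{j/N}}\,\chi(ND_{j/N}).
\]
By Lemma~\ref{lem:barrier}(i), $F$ is a smooth function on $\C$ supported in $\{\Re\zeta\ge\zeta_1\}$. Only indices with $0<D_{j/N}\le2/N$ contribute to $\bar\partial F$, and for these $|\nabla D_{j/N}|\le C|\zeta|^2$. Hence
\begin{equation}\label{eq:dbar}
|\bar\partial F|\le CN^5|\zeta|^8 .
\end{equation}
By Lemma~\ref{lem:barrier}(ii) and \eqref{eq:sum},
\begin{equation}\label{eq:WF}
\bigl|W(\gamma)e^{-Ng}-F\bigr|\le CN^4|\zeta|^6\bigl(1+\mathbf 1_{|\gamma|<\beta_c}\,e^{-N\Re g}\bigr)\qquad\text{on }\HH .
\end{equation}

We claim that, for fixed $N$, the function $F$ grows at most polynomially. Since $\gamma=\omega(\zeta+p/2)+O(1/|\zeta|)$, we have
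\begin{equation}\label{eq:asy}
g+\tfrac12\gamma^2=E_0\gamma-\tfrac12\log(1+\zeta)+O(1),\qquad\Re\zeta\ge\zeta_1 .
\end{equation}
By \eqref{eq:GS}, $|Z_N(\gamma)|\le e^{NE_0\Re\gamma}$. So $|W(\gamma)e^{-Ng}|\le(C|\zeta|)^{N/2}$, and \eqref{eq:WF} proves the claim in $\HH$. In the strip $\zeta_1\le\Re\zeta\le\zeta_0$, the quantity $\Re\gamma$ is bounded. As $\psi(\rho)\le\rho^2/2$, we get there
\[
\max_\kappa D_\kappa=\psi(|\gamma|)-\Re g\le(\Re\gamma)^2-\Re(g+\tfrac12\gamma^2)\le\log(C|\zeta|),
\]
and the claim follows from \eqref{eq:sum}.

Consequently $Fe^{-\sqrt\zeta}$ tends to zero at infinity, and the Cauchy--Pompeiu formula gives
\[
F(\zeta)e^{-\sqrt\zeta}=\frac1\pi\int_\C\frac{\bar\partial F(z)\,e^{-\sqrt z}}{\zeta-z}\,\dd^2z .
\]
By \eqref{eq:dbar}, $|F|\le CN^5$ on bounded sets. Inserting this in \eqref{eq:WF} yields
\[
|W(\gamma)|\le CN^5\bigl(e^{N\Re g}+\mathbf 1_{|\gamma|<\beta_c}\bigr)
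\]
on bounded subsets of $\HH$. For $|\gamma|>\beta_*$, this is the required bound. \qed

\section{Phases $B_1$ and $B_2$}\label{sec:B12}

\begin{proof}[Proof of Theorem~\ref{thm:B12}]
We may assume that $\mathcal K$ lies in one component $U$ of $B_1\cup B_2$. The function $f$ is harmonic on $U$. Let $\beta_0=0$ if $U=B_1$. Otherwise let $\beta_0\in U$ be real with $|\beta_0|$ large. Choose bounded domains with $\mathcal K\cup\{\beta_0\}\subset U_1\Subset U_2\Subset U$. By Proposition~\ref{prop:upper} and \eqref{eq:real}, w.h.p.\ the subharmonic function
\[
v=\log|Z_N|-Nf-C\log N
\]
satisfies $v\le0$ on $U_2$ and $v(\beta_0)\ge-2C\log N$.

Let $z_1,\dots,z_n$ be the zeros of $Z_N$ in $U_1$, and let $\mathcal G$ be the Green function of $U_2$. Then $v+\sum_j\mathcal G(\cdot,z_j)$ is non-positive on $U_2$ and harmonic on $U_1$. Evaluating at $\beta_0$ gives $n\le C'\log N$. Harnack's inequality then gives
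\begin{equation}\label{eq:harnack}
v(\beta)\ge-C'\log N+\sum_j\log|\beta-z_j|
\end{equation}
on a neighbourhood of $\mathcal K$.

Fix $\beta\in\mathcal K\setminus\{0\}$, and let $\theta$ be uniform on $[1,1+N^{-p}]$ and independent of $J$. W.h.p.\ $\theta\beta$ is at distance at least $N^{-p-1}$ from every $z_j$. By \eqref{eq:harnack}, $\log|Z_N(\theta\beta)|\ge Nf(\beta)-C''\log^2N$ w.h.p. Now $Z_N(\theta\beta)$ is the partition function at $\beta$ for the disorder $\theta J$. The total variation distance between the laws of $\theta J$ and $J$ is $O(N^{-p/2})$. So the same lower bound holds for $Z_N(\beta)$.
\end{proof}

\section{Phase $B_3$}\label{sec:B3}

In this section, we fix $\beta\notin\pm\Omega$ with $|\beta|>\beta_*$, and we put $r_0=r(|\beta|)$ and $W=W(\beta)$. The positive constants $c,C$ depend only on $p$ and $\beta$, and may change from line to line. Laplace's method gives $\E|W|^2=N^{O(1)}e^{2N\psi(|\beta|)}$. By Proposition~\ref{prop:upper}, we only need a lower bound on $|W|$.

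\subsection{Proof of Theorem~\ref{thm:B3}}
Realize $J$ as the value $J_1$ of a Brownian motion $(J_t)$, and let
\[
V_s=\E\bigl[|W|^2\,\big|\,J_{1-s}\bigr]\big/\E|W|^2 .
\]

\begin{proposition}\label{prop:entropy}
There is $c_1>0$ such that $\E[V_s\log V_s]\le N^{1-2c_1}$ for $s=N^{-c_1}$ and all large $N$.
\end{proposition}

We first deduce the theorem from this proposition.

\begin{proof}[Proof of Theorem~\ref{thm:B3}]
Given $J_{1-s}$, let $W=\sum_jW_j$ be the Hermite expansion of $W$ in $J_1-J_{1-s}$. Put $V_{s,j}=\E[|W_j|^2\,|\,J_{1-s}]/\E|W|^2$, so that $V_s=\sum_jV_{s,j}$. Then
\begin{equation}\label{eq:gen}
\E\sum_jz^jV_{s,j}=\frac{\iint e^{N|\beta|^2(1-s+zs)R^p}\dd x\,\dd y}{\iint e^{N|\beta|^2R^p}\dd x\,\dd y},
\end{equation}
which is at most $e^{|\beta|^2(z-1)sN}$ for $z\ge1$. Let $m_s=\sum_jjV_{s,j}/V_s$. As a function of $J_{1-s}$, the variable $V_s$ is a Gaussian convolution of $|W|^2$. Hence
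\begin{equation}\label{eq:semi}
\nabla^2\log V_s\ge-1/s,\qquad|\nabla\log V_s|^2\le4m_s/s .
\end{equation}
The second bound follows from Cauchy--Schwarz and $s\,\E[|\nabla W|^2\,|\,J_{1-s}]=m_sV_s\,\E|W|^2$. By \eqref{eq:gen}, $\E[V_sm_s]\le|\beta|^2sN$.

Let $\mathcal L(s)=-\E\log V_s$ and $s_0=N^{-c_1}$. By Talagrand's transport inequality \cite{T96}, the laws of $J_{1-s_0}$ under $\PP$ and under $V_{s_0}\PP$ can be coupled with mean square distance at most $2\E[V_{s_0}\log V_{s_0}]\le2N^{1-2c_1}$. Expand $\log V_{s_0}$ around the second point and use \eqref{eq:semi}. This gives
\[
\mathcal L(s_0)\le C\sqrt{N\cdot N^{1-2c_1}}+N^{1-2c_1}/s_0\le CN^{1-c_1}.
\]
For $\theta>0$, Jensen's inequality gives $\theta m_s\le\log\sum_je^{\theta j}V_{s,j}-\log V_s$. So by It\^o's formula, \eqref{eq:gen} and \eqref{eq:semi},
\[
-\mathcal L'(s)=\tfrac12\E|\nabla\log V_s|^2\le\frac2{\theta s}\bigl(\mathcal L(s)+|\beta|^2e^\theta sN\bigr).
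\]
Hence $\mathcal L(s)\le(s_0/s)^{2/\theta}(\mathcal L(s_0)+C_\theta s_0N)$ for $s\le s_0$. With $s=N^{-7}$ and $\theta=28/c_1$, we obtain $\mathcal L(s)\le CN^{1-c_1/2}$. Let $d=\lceil N^{1-c_1/3}\rceil$. Since $\E V_s=1$, it follows that $V_s\ge e^{-d}$ w.h.p.

By \eqref{eq:gen} with $z=N^6$, we have $\E\sum_{j>d}V_{s,j}\le CN^{-6d}$. Let $P=\sum_{j\le d}W_j$. Then w.h.p.\ $|W-P|^2\le N^{-5d}\E|W|^2$ and $\E[|P|^2\,|\,J_{1-s}]\ge\frac12e^{-d}\E|W|^2$. The Carbery--Wright inequality \cite[Theorem~8]{CW} states that a real polynomial $P_0$ of degree at most $d$ in Gaussian variables satisfies $\PP(|P_0|\le\alpha\|P_0\|_2)\le Cd\alpha^{1/d}$. Apply it conditionally, with $\alpha=N^{-2d}$, to whichever of $\Re P$ and $\Im P$ has the larger norm. We conclude that $|W|\ge N^{-3d}\|W\|_2$ w.h.p.
\end{proof}

\subsection{A recursion in the dimension}
Let $\delta>0$ be small, and set
\begin{equation}
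\eta=\delta^3,\qquad\e=\delta^{12},\qquad\delta^{-20}\le N\le\delta^{-40}.
\end{equation}
For a random variable $Y\ge0$, define the R\'enyi divergence
\[
\Theta(Y)=\e^{-1}\log\E(Y/\E Y)^{1+\e},\qquad\Theta(0)=0 .
\]
It is non-negative, it bounds the entropy of $Y/\E Y$ from above, and
\begin{equation}\label{eq:norm}
\|Y\|_{1+\e}=e^{\e\Theta(Y)/(1+\e)}\,\E Y .
\end{equation}
Call $Y$ \emph{negligible} if $\|Y\|_1\le e^{-c\delta^{10}N}$ and $\|Y\|_2\le e^{CN}$. By H\"older's inequality, a negligible $Y$ has $\|Y\|_{1+\e}\le1$. For $b\in\C$ and an integer $\ell\geq0$, let $w_b(x)=e^{bH_N(x)-Nb^2/2}$ and
\[
Y_{N,b,\ell}=\iint w_b(x)\overline{w_b(y)}R^\ell\,\dd x\,\dd y=\Bigl|\int w_b(x)\hat x^{\otimes\ell}\,\dd x\Bigr|^2 .
\]
This vanishes identically if $p$ is even and $\ell$ is odd.

\begin{proposition}\label{prop:rec}
Let $|b-\beta|\le\sqrt\delta$ and $\delta/4\le\ell/N\le4\delta$, and put $n_0=\lceil(1-\eta)N\rceil$. Then
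\[
\Theta(Y_{N,b,\ell})\le\sup\Theta(Y_{n_0,b',\ell'})+C\delta^c\eta N,
\]
where the supremum is over $|b'-b|+|\ell'/n_0-\ell/N|\le C\delta^5$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Let $\delta=N^{-1/40}$, define $s$ by $ps|\beta|^2r_0^p=\delta$, and put $b=\sqrt{1-s}\,\beta$. Let $\delta/2\le\ell/N\le2\delta$. Iterate Proposition~\ref{prop:rec} until the dimension $n$ drops below $\sqrt N$. This takes at most $C\eta^{-1}\log N$ steps. The parameters therefore move by $O(\delta^2\log N)$ in total, and they stay in the allowed range. At the end, $\Theta(Y)\le\log\E(Y/\E Y)^2\le Cn$. Summing the errors gives $\Theta(Y_{N,b,\ell})\le C\delta^cN$.

With $J_{1-s}/\sqrt{1-s}$ as the disorder, $V_{s,j}$ is a constant multiple of $Y_{N,b,pj}$. For $0\leq z\le2$, Laplace's method shows that \eqref{eq:gen} equals $N^{O(1)}\exp((z-1)\delta N/p+O(\delta^2N))$. So the sum of the $V_{s,j}$ with $pj/N\notin[\delta/2,2\delta]$ is negligible. By \eqref{eq:norm}, $\E[V_s\log V_s]\le\Theta(V_s)\le C\delta^cN$. By Jensen's inequality, the entropy of $V_s$ decreases in $s$. The claim follows for small $c_1$.
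\end{proof}

The rest of the section proves Proposition~\ref{prop:rec}.

\subsection{An interpolating family}
We may assume that $Y_{N,b,\ell}\not\equiv0$. Let $\lambda=\ell/N$, and let $r$ maximize $|b|^2R^p+\lambda\log R+\frac12\log(1-R^2)$ over $R\in[0,1)$. The maximum in \eqref{eq:psi} for $\rho=|\beta|$ is unique and non-degenerate. So $|r-r_0|\le C\sqrt\delta$, and
\begin{equation}\label{eq:stat}
\lambda=\frac{r^2}{1-r^2}-p|b|^2r^p .
\end{equation}
Put
\[
\xi(R)=|b|^2R^p+\frac\lambda2\Bigl(\frac Rr+\frac{R^p}{pr^p}\Bigr),\qquad
\bP(\dd x,\dd y)=\mathcal Z^{-1}e^{N\xi(R)}\dd x\,\dd y,
\]
where $\mathcal Z$ normalizes $\bP$. We write $\bE$ for the corresponding expectation. By \eqref{eq:stat}, $r$ is also the unique, non-degenerate maximizer of $\xi(R)+\frac12\log(1-R^2)$ on $[0,1)$. Hence
\begin{equation}\label{eq:mgf}
\bE\,e^{sN(R-r)}\le N^Ce^{Cs^2N},\qquad|s|\le\lambda/2 .
\end{equation}
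Here negative values of $R$ contribute no more than positive ones, because $\xi(R)+sR$ has non-negative coefficients.

Let $n_0\le n\le N$, $0\le\log t\le p\eta$ and $0\le u\le\delta^4$. Let $\Pi$ be the projection on the first $n$ coordinates. Let $\bJ=(J,h',h'')$, where $h',h''$ are independent standard Gaussian vectors in $\R^N$. Define
\[
v(x)=\bigl(\sqrt t\,b\,(\Pi\hat x)^{\otimes p},\ \sqrt{u/2}\,\hat x,\ i\sqrt{u/2}\,\hat x\bigr),\qquad T=v(x)+\overline{v(y)},
\]
\begin{equation}
\mathcal E=\exp\bigl(\sqrt N\,\bJ\cdot T-\tfrac N2T\cdot T\bigr),\qquad X=X_{n,t,u}=\bE\,\mathcal E,\qquad\la A\ra=\bE[A\mathcal E]/X .
\end{equation}
Then $\E X=1$ and $\E X^2\le e^{CN}$. If $\sqrt tJ$ and $\sqrt u(h',h'')$ are realized as Brownian motions, then $X$ and $X\la A\ra$ are martingales in each of $n$, $t$ and $u$. With $\la A;A'\ra=\la A\otimes A'\ra-\la A\ra\otimes\la A'\ra$, the derivatives in $\bJ$ are
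\begin{equation}\label{eq:grad}
\nabla\log X=\sqrt N\la T\ra,\qquad\nabla\la A\ra=\sqrt N\la A;T\ra .
\end{equation}

The bracket $\la\cdot\ra$ has complex weights, but it is a quadratic form in a Hilbert space. Let $w(x)=\exp(\sqrt N\bJ\cdot v(x)-\frac N2v(x)\cdot v(x))$, $L=\lambda N/4$ and $R''=R-\Pi\hat x\cdot\hat y$. Then
\[
\mathcal E\,e^{N\xi(R)}=w(x)\overline{w(y)}\,e^{LR}\exp\bigl(N\xi(R)-Nv(x)\cdot\overline{v(y)}-LR\bigr).
\]
Since $\eta\ll\delta$, the last exponent is a polynomial in $\Pi\hat x\cdot\hat y$ and $R''$ with non-negative coefficients. So the last factor is a positive definite kernel, and we can write it as $\mathcal Z\,(\Phi(x),\Phi(y))$ for some Hilbert space valued $\Phi$. Let $\mathbf e(z)=\sum_jz^{\otimes j}/\sqrt{j!}$ be the exponential vectors of the symmetric Fock space over $\C^N$. Then
\begin{equation}\label{eq:Psi}
X=\|\Psi\|^2,\qquad\Psi=\int w(x)\,\Phi(x)\otimes\mathbf e(\sqrt L\,\hat x)\,\dd x .
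\end{equation}
In particular $X>0$, because a measure on $S_N$ is determined by its moments.

We work under the probability measure
\[
\QQ=X^{1+\e}\,\PP\big/\E X^{1+\e},
\]
and write $\QQ[\cdot]$ for its expectation. It is invariant under orthogonal transformations of the first $n$ coordinates. A random tensor is \emph{bounded} if its norm has $L^k(\QQ)$ norms at most $C_k$ for all $k$. It is \emph{small} if, in addition, its $L^1(\QQ)$ norm is at most $C\delta^c$. We write $\approx$ when a difference is small. By H\"older's inequality, any contraction of a small tensor with a bounded one is small. A \emph{monomial} is a tensor product of at most $2p$ factors $\hat x$ or $\hat y$.

\begin{lemma}\label{lem:apriori}
Let $A$ be a monomial. Then $\la A\ra$ is bounded, and it becomes small if $1-\Pi$ is applied to one factor. The tensors
\[
\la(R-r)A\ra,\qquad\la R''A\ra,\qquad\la|\hat x-\Pi\hat x|^2A\ra,\qquad\la|\hat y-\Pi\hat y|^2A\ra
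\]
are small. The moment bounds on $\la A\ra$ hold under every probability measure whose density with respect to $X\PP$ has second moment at most $e^{C\e N}$.
\end{lemma}

\begin{proof}
Let $\mathsf a_i$ be the annihilation operators, so that $\mathsf a_i\mathbf e(z)=z_i\mathbf e(z)$. Let $\NN=\sum_i\mathsf a_i^*\mathsf a_i$ and $\NN''=\sum_{i>n}\mathsf a_i^*\mathsf a_i$. Given $\bJ$, regard these commuting operators as random variables, distributed according to the spectral measure of $\Psi/\|\Psi\|$. Their conditional generating functions are $\la e^{(z-1)LR}\ra$ and $\la e^{(z-1)LR''}\ra$.

Under $X\PP$, the mean of $z^\NN$ is thus $\bE e^{(z-1)LR}$. By \eqref{eq:mgf}, the event $|\NN/L-r|>s$ has probability at most $N^Ce^{-cL\min(s,s^2)}$. The mean of $2^{\NN''}$ is $\bE e^{LR''}\le e^{C\eta N}$, because $2R''\le|\hat x-\Pi\hat x|^2+|\hat y-\Pi\hat y|^2$ and each of $x,y$ is uniform under $\bP$. The density of $\QQ$ with respect to $X\PP$ has second moment at most $\E X^{1+2\e}\le(\E X^2)^{2\e}\le e^{C\e N}$. By Cauchy--Schwarz, under $\QQ$ or any other measure as in the statement,
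\begin{equation}\label{eq:number}
\|\NN/L-r\|_k\le C_k\sqrt{\e/\delta},\qquad\|\NN''/L\|_k\le C_k\,\eta/\delta .
\end{equation}

For a multi-index $I$, let $\mathsf a_I$ be the product of the corresponding $\mathsf a_i$. The entries of $\la A\ra$ are
\[
L^{-(|I|+|I'|)/2}\,(\mathsf a_I\Psi,\mathsf a_{I'}\Psi)/\|\Psi\|^2 .
\]
We have $\sum_{|I|=j}\|\mathsf a_I\Psi\|^2\le(\Psi,\NN^j\Psi)$. If one index is restricted to exceed $n$, then one factor $\NN$ can be replaced by $\NN''$. Multiplying $A$ by $R$, $R''$ or $|\hat x-\Pi\hat x|^2$ amounts to applying $\NN/L$, $\NN''/L$ or $\mathsf A/L$ to $\mathsf a_I\Psi$, where $\mathsf A=\sum_{i>n}\mathsf a_i^2$. Finally,
\[
\mathsf A^*\mathsf A\le\NN''(\NN''+N-n).
\]
Indeed, in $d$ variables, $\mathsf A^*\mathsf A$ is the operator $(z\cdot z)\Delta$ on polynomials, and its eigenvalue on $(z\cdot z)^j$ times a harmonic polynomial of degree $l$ is $2j(2j+2l+d-2)$. All claims now follow from Cauchy--Schwarz and \eqref{eq:number}.
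\end{proof}

For fixed $N$, the function $X$ is a Gaussian convolution of a non-negative function, so $X\ge e^{-C_N(1+|\bJ|^2)}$. Since $X\la e^{LR}\ra\le e^{C_N(1+|\bJ|)}$, the proof above shows that all brackets grow at most polynomially in $\bJ$. This justifies the integrations by parts below.

Write $\Theta(n,t,u)=\Theta(X_{n,t,u})$. It is non-decreasing in each variable. By It\^o's formula, \eqref{eq:grad} and Lemma~\ref{lem:apriori},
\begin{equation}\label{eq:dt}
t\,\partial_t\Theta=\tfrac{1+\e}2\,\QQ|\nabla_J\log X|^2\le CN,\qquad\partial_u\Theta\le CN .
\end{equation}

For $n>n_0$, let $\mathbf j$ be the vector of those entries of $J$ whose largest index is $n$. A superscript $-$ refers to the parameters $(n-1,t,u)$, so $X^-$ is obtained from $X$ by integrating out $\mathbf j$. Let $\varpi\propto X^{1+\e}$ be the conditional density of $\mathbf j$ under $\QQ$, with respect to the Gaussian measure. Then
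\begin{equation}\label{eq:row}
\Theta-\Theta^-\le\QQ\log\frac X{X^-}\le\QQ\log\varpi\le\frac{(1+\e)^2}2\,\QQ|\nabla_{\mathbf j}\log X|^2\le\frac{(1+\e)^2p}{2n}\,\QQ|\nabla_J\log X|^2\le C .
\end{equation}
The first inequality is Jensen's, applied to $e^{\e(\Theta^--\Theta)}=\QQ(X^-/X)^\e$. The second holds because $X/X^-$ is a probability density in $\mathbf j$. The third is the Gaussian logarithmic Sobolev inequality \cite{Gross}. The fourth follows from the symmetry of the first $n$ coordinates.

Let $m=\la\hat x\ra$, so that $\la\hat y\ra=\bar m$. Call $(n,t,u)$, $n>n_0$, \emph{good} if for all monomials $A$,
\begin{equation}
\QQ|\la A;\hat x\ra|^2+\QQ|\la A;\hat y\ra|^2\le\delta\qquad\text{and}\qquad\QQ|m-m^-|^2\le\delta .
\end{equation}

\begin{lemma}\label{lem:pin}
If $(n,\log t,u)$ is uniform on its range, then the probability that $(n,t,u)$ is not good is at most $C\delta^2$.
\end{lemma}

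\begin{proof}
Under $X\PP$, the bracket $\la A\ra$ is a martingale in $u$. Apply It\^o's formula to $X^\e|\la A\ra|^2$. Every term in which $X^\e$ is differentiated carries a factor $\e$. So Lemma~\ref{lem:apriori} gives
\[
\partial_u\QQ|\la A\ra|^2=N\,\QQ\bigl[|\la A;\hat x\ra|^2+|\la A;\hat y\ra|^2\bigr]+O(\e N).
\]
Hence the average over $u$ of the expectation on the right is at most $C/(\delta^4N)+C\e$.

Let $\QQ'$ be the probability measure proportional to $X(X^-)^\e\PP$. The relative entropy of $\QQ$ with respect to $\QQ'$ is $\e\,\QQ\log(X/X^-)-\e(\Theta-\Theta^-)$, which is at most $C\e$ by \eqref{eq:row}. So the two measures are within $C\sqrt\e$ in total variation. By Lemma~\ref{lem:apriori}, $m$ and $m^-$ have bounded moments under both. Under $\QQ'$, the variables other than $\mathbf j$ have law $\QQ^-$, and $m^-$ is the conditional mean of $m$ given these variables. Therefore
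\[
\QQ|m-m^-|^2\le\QQ|m|^2-\QQ^-|m^-|^2+C\e^{1/4}.
\]
The right side telescopes in $n$, so its average is at most $C/(\eta N)+C\delta^3$. Markov's inequality completes the proof.
\end{proof}

\subsection{The cavity step}
Put $(z^1,z^2)=(\hat x,\hat y)$, $(m^1,m^2)=(m,\bar m)$ and $(\beta_1,\beta_2)=(\beta,\bar\beta)$. Define the $2\times2$ matrices
\[
\Sigma=\begin{pmatrix}1&r_0\\r_0&1\end{pmatrix},\qquad Q_{aa'}=m^a\cdot m^{a'},\qquad\Lambda_{aa'}=p\,\beta_a\beta_{a'}Q_{aa'}^{p-1}.
\]
At a good triple, induction on the degree shows that $\la A\ra\approx A(m,\bar m)$ for every monomial $A$. By Lemma~\ref{lem:apriori}, we also have
\begin{equation}\label{eq:factor}
\la(z^a\cdot z^{a'})A\ra\approx\la(\Pi z^a\cdot z^{a'})A\ra\approx\Sigma_{aa'}A(m,\bar m).
\end{equation}
Up to small errors, we may replace $\sqrt t\,b$ by $\beta$ and drop $\Pi$ from the factors of a monomial.

\begin{lemma}\label{lem:fixed}
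At a good triple, $\Xi:=Q-\Sigma\Lambda(\Sigma-Q)$ and $(|m|^2-r_0)_+$ are small.
\end{lemma}

\begin{proof}
By \eqref{eq:Psi} and Cauchy--Schwarz, $|m|^2\le\la R\ra\approx r_0$. This proves the second claim. For the first, fix $a,a'\in\{1,2\}$ and put
\[
\mathcal D_i=\sum_{d=1}^2\Bigl((z^a\cdot z^d)\,\partial_{z_i^d}-z^d_i\;z^a\cdot\nabla_{z^d}\Bigr).
\]
The measure $\bP$ is invariant under rotations in the $(i,j)$ plane. Apply their generator to $z_j^a\mathcal E$ and sum over $j$. This gives
\[
(N-1)\,\bE[z_i^a\mathcal E]=\bE[\mathcal D_i\mathcal E]=\sqrt N\,\bE\bigl[(\bJ-\sqrt NT)\cdot\mathcal D_iT\ \mathcal E\bigr].
\]
Let $\varphi$ be a fixed polynomial in the entries of $Q$. Multiply by $X^\e\varphi\,m_i^{a'}$, sum over $i$, and integrate by parts in $\bJ$. By \eqref{eq:grad}, we get
\[
\frac{N-1}N\,\QQ[\varphi Q_{aa'}]=\QQ\sum_i\Bigl(\varphi\la z_i^{a'};T\ra+m_i^{a'}\frac{\nabla\varphi}{\sqrt N}+\e\varphi\,m_i^{a'}\la T\ra\Bigr)\cdot\la\mathcal D_iT\ra .
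\]
The tensor $\la z^{a'};T\ra$ is small, hence so is $N^{-1/2}\nabla\varphi$. The tensor $\sum_im_i^{a'}\la\mathcal D_iT\ra$ is bounded. So the last two terms contribute $O(\delta^c)$.

In the first term, the part of $\mathcal D_i$ containing $z_i^d$ produces a contraction of the small tensor $\la z^{a'};T\ra$ with a bounded one. In the other part of $\mathcal D_i$, the components $h',h''$ contribute $u$ times a bounded quantity. Up to a small error, what remains is $\varphi$ times
\[
p\sum_{d,d'}\beta_d\beta_{d'}\bigl\la(z^a\cdot z^d)(\Pi z^d)^{\otimes(p-1)}\bigr\ra\cdot\sum_{i\le n}\bigl\la z_i^{a'};z_i^{d'}(\Pi z^{d'})^{\otimes(p-1)}\bigr\ra
\approx\sum_{d,d'}\Sigma_{ad}\Lambda_{dd'}(\Sigma-Q)_{d'a'},
\]
where we used \eqref{eq:factor}. Thus $\QQ[\varphi\,\Xi_{aa'}]=O(\delta^c)$. Complex conjugation permutes the entries of $Q$, so we may take $\varphi=\overline{\Xi_{aa'}}$.
\end{proof}

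The next lemma classifies the exact solutions. It is the only place where we use that $\beta\notin\pm\Omega$.

\begin{lemma}\label{lem:alg}
Let $m$ be a complex vector with $|m|^2\le r_0$ and $\Xi=0$. Then $(\Sigma-Q)^{-1}=\Sigma^{-1}+\Lambda$. The eigenvalues $\mu_1,\mu_2$ of $(\Sigma-Q)^{-1}\Sigma$ lie in a fixed interval $[c_0,1/c_0]\subset(0,\infty)$, and $G(\mu_1)+G(\mu_2)\le0$.
\end{lemma}

\begin{proof}
The equation $\Xi=0$ reads $(1+\Sigma\Lambda)(\Sigma-Q)=\Sigma$, which gives the first claim. Write $q=m\cdot m$, $|q|=r_0s$ and $|m|^2=r_0\tilde s$, so that $0\le s\le\tilde s\le1$. Let $S=\mu_1\mu_2=\det\Sigma/\det(\Sigma-Q)$. Recall that $p|\beta|^2r_0^{p-2}(1-r_0^2)=1$. Taking the off-diagonal entry and the determinant of
\[
\Lambda=(\Sigma-Q)^{-1}-\Sigma^{-1}=(\Sigma-Q)^{-1}Q\,\Sigma^{-1},
\]
we find
\begin{equation}\label{eq:two}
S(1-\tilde s)=1-\tilde s^{p-1},\qquad S(\tilde s^2-s^2)=\tilde s^{2p-2}-s^{2p-2}.
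\end{equation}
If $s<\tilde s<1$, then the first equation gives $S\ge(p-1)\tilde s^{p-2}$ and the second gives $S\le(p-1)\tilde s^{2p-4}$. This is impossible, so three cases remain. In each of them, the bounds on $\mu_1,\mu_2$ can be read off from the formulas.

\emph{Case $s=\tilde s<1$.} Here $\det Q=0$, so the eigenvalues are $1$ and $S$. By \eqref{eq:two}, $1\le S\le p-1$. Hence $G(1)+G(S)\le0$.

\emph{Case $s<\tilde s=1$.} Again $1\le S\le p-1$ by \eqref{eq:two}. Now $\Sigma-Q$ is diagonal, $S=(1-r_0^2)/|1-q|^2$, and
\[
\mu_1+\mu_2=2\Re\frac1{1-q}=1+\frac{1-|q|^2}{|1-q|^2}\ge1+S .
\]
So the eigenvalues are real and positive, and
\[
G(\mu_1)+G(\mu_2)=\frac{\mu_1+\mu_2}p\Bigl(1-\frac{p-1}S\Bigr)+\frac{2(p-2)}p-\log S\le G(1)+G(S)\le0 .
\]

\emph{Case $s=\tilde s=1$.} The eigenvalues are $1$ and $S=(1-r_0^2)/|1-q|^2=1+2\Re\zeta$, where $\zeta=q/(1-q)$. We must show that $S\le\mu$. Suppose not, so that $\zeta\in\HH$. The diagonal equation $(1-q)^{-1}=(1-r_0^2)^{-1}+p\beta^2q^{p-1}$, together with $|q|=r_0$, gives
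\[
\beta^{-2}=pS\,q^{p-2}(1-q)^2=(S/\mu)\,\gamma(\zeta)^{-2}.
\]
So one of $\pm\beta$ has the same argument as $\gamma(\zeta)$. By symmetry, let $\Im q\ge0$. Increase $\arg q$, keeping $|q|=r_0$, until $\zeta$ reaches $\partial\HH$. Along the way, $\dd\arg\gamma/\dd\arg q=\Re\zeta-\zeta_1>0$. At the endpoint, $(1-r_0^2)/|1-q|^2=\mu$, so $pk(\zeta)=r_0^2/(1-r_0^2)$. The endpoint is therefore $\zeta_{|\beta|}$. By Lemma~\ref{lem:geom}(iii), $\beta\in\pm\Omega$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:cavity}
At a good triple, $\Theta-\Theta^-\le\frac{p-1}n\,t\,\partial_t\Theta+C\delta^c$.
\end{lemma}

\begin{proof}
We sharpen the logarithmic Sobolev inequality in \eqref{eq:row}. Write it in terms of Lebesgue densities and apply it to $\mathsf B^{-1/2}\mathbf j$, where $\mathsf B$ is a positive definite matrix that does not depend on $\mathbf j$. This gives
\begin{equation}\label{eq:stam}
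2\,\QQ\log\varpi\le\QQ\Bigl[|\nabla_{\mathbf j}\log\varpi|^2+\tr\bigl((\mathsf B-1)(1-\nabla_{\mathbf j}^2\log\varpi)\bigr)-\log\det\mathsf B\Bigr].
\end{equation}
To choose $\mathsf B$, let $U^a=\sqrt p\,\beta_a(m^a)^{\otimes(p-1)}$, so that $U^a\cdot U^{a'}=\Lambda_{aa'}$. Define
\[
\mathsf I(m)=1-\sum_{a,a'}(\Sigma-Q)_{aa'}\,U^a\otimes U^{a'} .
\]
This is a real symmetric operator on $(\R^N)^{\otimes(p-1)}$. Apart from the eigenvalue $1$, it has the same spectrum as the $2\times2$ matrix $1-(\Sigma-Q)\Lambda$. Let $\mathsf B(m)$ be obtained from $\mathsf I(m)$ by clipping the eigenvalues to $[c_0,1/c_0]$ and inverting. Then $\mathsf B(m)-1$ has rank at most two. Both $\mathsf B(m)$, in the Hilbert--Schmidt norm, and $\log\det\mathsf B(m)$ are locally Lipschitz in $m$, with a constant that is polynomial in $|m|$ and independent of $N$.

Let $m'$ be the projection of $m^-$ on the first $n-1$ coordinates. It does not depend on $\mathbf j$. By goodness, Lemma~\ref{lem:apriori} and symmetry, $m'\approx m$. Let $\iota$ insert the $n$th basis vector into each of the $p$ possible slots of a tensor, add the results, and divide by $\sqrt p$. It embeds $(\R^{n-1})^{\otimes(p-1)}$ isometrically in the space of $\mathbf j$. We use $\mathsf B=1+\iota(\mathsf B(m')-1)\iota^{\mathsf T}$ in \eqref{eq:stam}. By \eqref{eq:grad}, the trace there equals $\tr\bigl((\mathsf B(m')-1)(1-\mathsf M_n)\bigr)$, where, with $(b_1,b_2)=(b,\bar b)$,
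\[
\mathsf M_i=(1+\e)\,tpN\sum_{a,a'}b_ab_{a'}\bigl\la z_i^a(z^a)^{\otimes(p-1)};z_i^{a'}(z^{a'})^{\otimes(p-1)}\bigr\ra .
\]

The tensor $\mathsf M_n$ is bounded. To see this, use the rotation invariance of $\QQ$ to replace the $n$th basis vector by an independent uniform unit vector $\mathbf n\in\R^n$. For a tensor valued bilinear form $\mathsf T$ on $\R^n$, the $L^k$ norm of $n\,\mathsf T(\mathbf n,\mathbf n)$ is at most $C_k(|\tr\mathsf T|+|\mathsf T|)$. In our case both terms are bounded, by Lemma~\ref{lem:apriori}.

We may therefore replace $m'$ by $m$, at a cost of $O(\delta^c)$. After that, symmetry allows us to replace $\mathsf M_n$ by $\frac1n\sum_{i\le n}\mathsf M_i$. By \eqref{eq:factor}, this average is $\approx1-\mathsf I(m)$. Also, $\frac1n|\nabla_J\log X|^2\approx\frac1p\tr\Lambda Q$. Combining \eqref{eq:dt}, \eqref{eq:row} and \eqref{eq:stam}, we obtain
\begin{gather*}
\Theta-\Theta^--\frac{p-1}n\,t\,\partial_t\Theta\le\tfrac12\QQ\,\mathcal F(m)+C\delta^c,\\
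\mathcal F(m)=\tfrac1p\tr\Lambda Q+\tr\bigl((\mathsf B(m)-1)\mathsf I(m)\bigr)-\log\det\mathsf B(m).
\end{gather*}

Suppose that $m$ is as in Lemma~\ref{lem:alg}. Then $1-(\Sigma-Q)\Lambda$ has eigenvalues $1/\mu_j$, so no clipping occurs. Also $\tr\Lambda Q=\sum_j(\mu_j-1)^2/\mu_j$. Hence
\[
\mathcal F(m)=\sum_j\Bigl(\frac{(\mu_j-1)^2}{p\mu_j}+1-\frac1{\mu_j}-\log\mu_j\Bigr)=G(\mu_1)+G(\mu_2)\le0 .
\]
In general, $\mathcal F$ and $\Upsilon=|\Xi|+(|m|^2-r_0)_+$ depend only on $Q$, and every $Q$ arises from some $m\in\C^2$. The function $\Upsilon$ is continuous and semialgebraic on $\C^2$. By the \L ojasiewicz inequality \cite[Theorem~6.4]{BM}, the distance from $m$ to $\{\Upsilon=0\}$ is at most $C\Upsilon^c$ for $|m|\le1$. So $\mathcal F\le C\Upsilon^c$ for $|m|\le1$. By Lemma~\ref{lem:fixed}, $\Upsilon$ is small, and in particular $\QQ(|m|>1)\le C\delta^c$. Since $\mathcal F(m)$ is bounded, $\QQ\,\mathcal F(m)\le C\delta^c$.
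\end{proof}

\subsection{Proof of Proposition~\ref{prop:rec}}
We compare $Y_{N,b,\ell}$ with the family $X$, lower the dimension within that family, and then return to the family $Y$.

\emph{Step 1.} Expand $\exp(N\xi(R)-N|b|^2R^p)=\sum_j\alpha_jR^j$. Then
\[
\mathcal ZX_{N,1,0}=\sum_j\alpha_jY_{N,b,j}\ge\alpha_\ell Y_{N,b,\ell}.
\]
The ratio $\alpha_\ell r^\ell/\sum_j\alpha_jr^j$ is the probability that $P_1+pP_2=\ell$, for independent Poisson variables $P_1,P_2$ with means $\ell/2$ and $\ell/(2p)$. So it is at least $N^{-C}$. Laplace's method at $R=r$ now gives $\alpha_\ell\E Y_{N,b,\ell}\ge N^{-C}\mathcal Z$. By \eqref{eq:norm},
\begin{equation}\label{eq:step1}
\Theta(Y_{N,b,\ell})\le\Theta(N,1,0)+C\e^{-1}\log N .
\end{equation}

\emph{Step 2.} Let $s_n=\sum_{j=n+1}^N(p-1)/j$, and let $\bar\Theta_n$ be the average of $\Theta(n,e^{s_n+s},u)$ over $s,u\in[0,\delta^4]$. By \eqref{eq:dt}, up to an error $O(\delta^{-4}/N)$, the difference $\bar\Theta_n-\bar\Theta_{n-1}$ is the average of
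\[
\Theta-\Theta^--\frac{p-1}n\,t\,\partial_t\Theta\qquad\text{at }(n,e^{s_{n-1}+s},u).
\]
As $n$, $s$ and $u$ vary, these triples fill a fraction of order $\delta$ of the range in Lemma~\ref{lem:pin}. So at most a fraction $C\delta$ of them are not good. Use Lemma~\ref{lem:cavity} at the good triples and \eqref{eq:row} at the others. This gives $\bar\Theta_N\le\bar\Theta_{n_0}+C\delta^c\eta N$. Since $s_{n_0}=(p-1)\log(N/n_0)+O(1/N)$, monotonicity and \eqref{eq:dt} yield
\begin{equation}\label{eq:step2}
\Theta(N,1,0)\le\Theta\bigl(n_0,(N/n_0)^{p-1},0\bigr)+C\delta^c\eta N .
\end{equation}

\emph{Step 3.} From now on, $n=n_0$, $t=(N/n)^{p-1}$ and $u=0$. Write $\Pi x=\varrho(x)\,x'$ with $x'\in S_n$, and put $\tilde R=x'\cdot y'/n$. By the choice of $t$, the weight $w(x)$ equals the weight $w_{b\varrho^p}(x')$ of the model in dimension $n$. Let $\nu$ be the density of $\varrho$ under $\dd x$. Conditioning on $\varrho$ in \eqref{eq:Psi} gives $\Psi=\int\nu(\varrho)\Psi_\varrho\,\dd\varrho$, where
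\[
\|\Psi_\varrho\|^2=\sum_j\alpha_j(\varrho)\,Y_{n,b\varrho^p,j},\qquad\alpha_j(\varrho)\ge0 .
\]
The coefficients are non-negative because the kernel in \eqref{eq:Psi} is a power series in $\tilde R$ and $R''$ with non-negative coefficients, and $R''$ has non-negative moments under $\dd x\,\dd y$ given $\Pi x$ and $\Pi y$.

Consider the part of $\Psi$ with $|\varrho-1|>\delta^5$. The mean of its squared norm is at most $\bP(|\varrho(x)-1|>\delta^5)\le Ce^{-c\delta^{10}N}$. So this squared norm is negligible.

Now let $|\varrho-1|\le\delta^5$, and let $\nu_n$ be the density of the overlap of two independent uniform points of $S_n$. The density of $(\varrho(x),\varrho(y),\tilde R)$ under $\bP$, at the point $(\varrho,\varrho,\tilde R)$, is
\begin{equation}\label{eq:dens}
\nu(\varrho)^2\sum_j\alpha_j(\varrho)\,\tilde R^j\,e^{n|b\varrho^p|^2\tilde R^p}\,\nu_n(\tilde R).
\end{equation}
Since $\delta^5\ll\eta$, the logarithm of the joint density is $N^C$-Lipschitz near such points, as long as $0\le\tilde R\le1-c$. Given $R$, the pair $(x,y)$ is a uniform rotation of a fixed pair. By concentration of measure and \eqref{eq:mgf}, $\bP(|\tilde R-r|>2\delta^5)\le e^{-c\delta^{10}N}$. Hence, for $0\le\tilde R\le1-c$, the expression \eqref{eq:dens} is at most $N^C$, and it is at most $e^{-c\delta^{10}N}$ if $|\tilde R-r|>3\delta^5$.

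We have $\sum_j2^j\alpha_j(\varrho)\le e^{CN}$. So the terms with $j>C_1N$ have a negligible sum if $C_1$ is large. For $j\le C_1N$, let $r_j\le1-c$ maximize $|b\varrho^p|^2R^p+(j/n)\log R+\frac12\log(1-R^2)$ over $[0,1)$. By Laplace's method, $\nu(\varrho)^2\alpha_j(\varrho)\E Y_{n,b\varrho^p,j}$ is at most $N^C$ times the value of \eqref{eq:dens} at $\tilde R=r_j$. So the terms with $|r_j-r|>3\delta^5$ also have a negligible sum. Each remaining term has mean at most $N^C$. For these terms, \eqref{eq:stat} and the corresponding equation for $r_j$ give $|j/n-\lambda|\le C\delta^5$.

By Minkowski's inequality in $\varrho$ and in $j$, together with \eqref{eq:norm}, we conclude that
\[
\Theta\bigl(n_0,(N/n_0)^{p-1},0\bigr)\le\sup\Theta(Y_{n_0,b',\ell'})+C\e^{-1}\log N,
\]
with the supremum as in the proposition. Since $\e^{-1}\log N\le\delta\eta N$, this bound, \eqref{eq:step1} and \eqref{eq:step2} complete the proof. \qed

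\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:zeros}}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every $\beta\notin\partial B_1$ is covered by Theorem~\ref{thm:B12} or by Theorem~\ref{thm:B3}. This gives the pointwise statement.

The functions $f_N=\frac1N\log|Z_N|$ are subharmonic, and $f_N(0)=0$. Every subsequence has a further subsequence along which two things hold almost surely. First, $\limsup f_N\le f$ locally uniformly, by Proposition~\ref{prop:upper}. Second, $f_N\to f$ on a countable dense set. By \cite[Theorems~3.2.12 and~3.2.13]{Hor}, this subsequence is precompact in $L^1_{\rm loc}$, and each subharmonic limit point $f_\infty$ satisfies $f\ge f_\infty\ge\liminf f_N$ everywhere. So $f_\infty=f$ on a dense set. As $f_\infty$ is upper semicontinuous and $f$ is continuous, $f_\infty=f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zeros}]
The normalized counting measure of the zeros is $\frac1{2\pi}\Delta f_N$. By Theorem~\ref{thm:main}, it converges to $\frac1{2\pi}\Delta f$ in the sense of distributions, and hence vaguely. It remains to compute $\Delta f$.

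The function $f$ is harmonic on $B_1\cup B_2$. On $B_3$, with $\rho=|\beta|$ and $r=r(\rho)$,
\[
\rho\psi'(\rho)=\rho^2r^p=\frac{r^2}{p(1-r^2)},\qquad\frac{\dd\log\rho}{\dd r}=\frac{pr^2-p+2}{2r(1-r^2)} .
\]
So $\Delta f=\rho^{-1}(\rho\psi')'=4r^p/(pr^2-p+2)$, which gives (i). Across $\partial B_1\cap\partial B_3$, the normal derivative of $f$ jumps by $\psi'(\beta_*+)=\beta_*r^p$, which gives (ii). Across $\partial B_1\cap\partial B_2$, it jumps by $|\dd g/\dd\beta|=|k(\zeta)|/|\beta|$, which gives (iii). On $\partial B_2\cap\partial B_3$, the derivative $\dd g/\dd\log\beta=k(\zeta)$ is real and equals $\rho\psi'(\rho)$, by Lemma~\ref{lem:geom}(iii). So $f$ is continuously differentiable there, and this boundary carries no mass. Finally, $\Delta f$ has no atoms, because $f$ is locally bounded.
\end{proof}

\end{document}
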